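# The representation growth of $\mathrm{SL}_n(\mathbb Z)$ has degree between 1/4 and 1/3 for large $n$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\zeta_\Gamma(s)=\sum_\pi(\dim\pi)^{-s}$, where $\pi$ runs over the finite-dimensional irreducible complex representations of $\Gamma$ (continuous if $\Gamma$ is profinite). Its abscissa of convergence $\rho(\Gamma)$ is the degree of representation growth. Larsen and Lubotzky [LL] asked for its value when $\Gamma$ is an arithmetic group, or a compact open subgroup $U$ of an absolutely almost simple group $G$ over a local field. They singled out $\mathrm{SL}_n(\mathbb Z_p)$ as the test case.

We work in characteristic zero. Write $r$ for the absolute rank of $G$ and $\kappa$ for the number of positive roots. The best previous results are as follows.

* **Lower bounds.** One has $\rho(U)\ge r/\kappa$, and $\rho(U)\ge 1/15$ if $G$ is isotropic [LL]. For $\mathrm{SL}_n(\mathbb Z_p)$ the argument of [LL] gives $2/11-o(1)$.
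* **Upper bounds.** Aizenbud and Avni [AA1, AA2] proved the bound $22$ for $\mathrm{SL}_n$. Budur [B] proved $\rho(\mathrm{SL}_n(\mathbb Z_p))<2$, and $\rho(\mathrm{SL}_n(\mathbb Z))\le2$ for $n\ge3$. Herbig, Schwarz and Seaton [HSS] proved $\rho(U)<2$ in all types. These proofs use surface groups, which detect $\zeta$ only at even integers.
* **Exact values.** One has $\rho(U)=r/\kappa$ for anisotropic groups [LL], for $\mathrm{SL}_2$ [J], and, with restrictions on small primes, for type $A_2$ [AKOV1] and $\mathrm{SL}_4$ [Z].

We prove three theorems.

**Theorem A.** There is a constant $\rho_*<1/3$ such that, for all sufficiently large $n$ and all primes $p$,
$$\tfrac14\le\rho(\mathrm{SL}_n(\mathbb Z_p))\le\rho(\mathrm{SL}_n(\mathbb Z))\le\rho_* .$$
For every $n\ge2$ one has $\rho(\mathrm{SL}_n(\mathbb Z_p))\ge\lfloor n^2/4\rfloor/(n^2-1)$.

By [AKOV2, Theorem 1.1], the same bounds hold for every arithmetic group of type $A_{n-1}$ over a number field that has the congruence subgroup property.

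**Theorem B.** In every type $\rho(U)\le1$, with equality exactly in type $A_1$.

This gives, in characteristic zero, the optimal value of the absolute constant asked for in [LL, §11].

**Theorem C.** Let $D$ be a central division algebra of degree $d$ over a $p$-adic field. For every compact open $U\subset \mathrm{SL}_2(D)$,
$$\rho(U)=\max\Big\{\frac1d,\ \frac{d^2}{4d^2-1}\Big\}.$$

To our knowledge these are the first exact values for isotropic groups of unbounded dimension, and (for $d\ge4$) the first that differ from $r/\kappa$.

We do not determine $\rho(\mathrm{SL}_n(\mathbb Z_p))$ exactly. We conjecture that it equals $\max\{2/n,\lfloor n^2/4\rfloor/(n^2-1)\}$.

**Method.** The abscissa is attained by an extremal family of adjoint orbits. Moving this family slightly in the Bruhat–Tits building cannot improve it, and this gives an inequality for a finite-dimensional Lie algebra (Theorem 3.1). The relevance of the building was predicted in [LL, §11]. The Lie algebra refines the "shadows" of Avni, Klopsch, Onn and Voll, and is analogous to the Lagrangian subalgebras that Drinfeld attaches to Poisson homogeneous spaces.

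We write $x_+=\max(x,0)$.

## 2. The abscissa as an extremal ratio

Let $F$ be a finite extension of $\mathbb Q_p$, or $\mathbb C$. Since $\rho$ is a commensurability invariant, we take $G$ adjoint. Let $\mathfrak g$ be its Lie algebra, of dimension $N$, with a nondegenerate invariant form $\langle\,,\rangle$.

Call $k$ *admissible* if it is the function field of a smooth irreducible $F$-variety with an $F$-point. By the Lang–Nishimura lemma, a proper $F$-variety with a $k$-point then has an $F$-point. Put $R=k[[t]]$ and $K=k((t))$. The $F$-derivations $\partial$ of $k$ act on $K$ coefficientwise.

For a square matrix $T$ over $K$, let $\ell(T)$ be the length of $(TR^a+R^a)/R^a$. This is the largest pole order of a minor of $T$, the empty minor $1$ included. For $X\in\mathfrak g_K$ put
$$c(X)=\ell(\operatorname{ad}X),\qquad M(X)=\sum_\partial R\,\partial X\subset\mathfrak g_K/(\mathfrak g_R+[X,\mathfrak g_R]),$$
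and let $m(X)$ be the length of $M(X)$. Think of $X$ as a family of orbits of dimension $c(X)$ with $m(X)$ parameters.

Both numbers are unchanged by $X\mapsto \operatorname{Ad}(g)X+\nu$ with $g\in G(R)$ and $\nu\in\mathfrak g_R$. Both are multiplied by $e$ under $t\mapsto t^e$. If $c(X)=0$, then $X$ is integral and $m(X)=0$. Define
$$\delta(\mathfrak g)=\sup m(X)/c(X),$$
over all admissible $k$ and all $X$ with $c(X)>0$. Call $X$ *extremal* if it attains the supremum.

**Proposition 2.1.** Extremal elements exist. If $F$ is $p$-adic, then $\rho(U)=2\delta(\mathfrak g)\le2\delta(\mathfrak g_{\mathbb C})$.

*Proof.* By Hironaka's theorem, $\mathfrak g$ has a smooth projective compactification $Y$, with strict normal crossings boundary $\bigcup E_i$, on which the minors of $\operatorname{ad}$ generate $\mathcal O(\sum c_iE_i)$. Each $c_i$ is positive, because the entries of $\operatorname{ad}$ span $\mathfrak g^*$. Let the volume form of $\mathfrak g$ have pole order $v_i+1$ along $E_i$, and put
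$$\gamma=\max\{v_i/c_i: E_i(F)\neq\emptyset\}.$$
We show that $\delta(\mathfrak g)=\gamma-1$.

Given $X$, let $\tilde X=\operatorname{Ad}(g)X+\nu$, where $(g,\nu)$ is the generic point of $G\times\mathfrak g$ over $k$. The derivatives of $\tilde X$ span a lattice containing the integral lattice with colength $c(X)+m(X)$. So some determinant $\det(\partial_1\tilde X,\dots,\partial_N\tilde X)$ has this pole order.

The point $\tilde X$ extends to an arc in $Y$, meeting each $E_i$ with some multiplicity $a_i\ge0$. If $a_i>0$, then $E_i(F)\ne\emptyset$. Since $\partial f/f$ is integral for every nonzero Laurent series $f$, logarithmic forms take integral values on the $\partial_j$. Hence
$$c(X)+m(X)\le\sum a_iv_i\le\gamma\sum a_ic_i=\gamma\, c(X).$$

For equality, take $E_i$ attaining $\gamma$. Its completed local ring is $F(E_i)[[z]]$. Substituting $z=ut$ in the tautological point gives an $X$ over $k=F(E_i)(u)$ with $c(X)=c_i$. The derivation $u\partial_u$ and the derivations of $F(E_i)$ give a determinant of pole order $v_i$, so $c(X)+m(X)\ge v_i$. Thus $\delta(\mathfrak g)=\gamma-1$ is attained. Extending $F$ to $\mathbb C$ can only increase $\gamma$.

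Now let $F$ be $p$-adic and replace $U$ by $\exp\mathfrak l$ for a small Lie lattice $\mathfrak l$. By the orbit method [J, GS], the irreducible representations correspond to the orbits $\Omega\subset\mathfrak g/\mathfrak l^\perp$ and have degree $|\Omega|^{1/2}$. The orbit of $X$ has size $[\mathfrak l:\mathfrak l\cap(\operatorname{ad}X)^{-1}\mathfrak l^\perp]$. Up to bounded factors this is $\|\operatorname{ad}X\|$, the largest absolute value of a minor. So $\zeta_U(s)$ converges exactly when
$$\int_{\mathfrak g}\|\operatorname{ad}X\|^{-1-s/2}\,dX$$
does. In local coordinates on $Y(F)$ the integrand is comparable to $\prod|z_i|^{(1+s/2)c_i-v_i-1}$. The integral therefore converges exactly when $1+s/2>\gamma$. ∎

The next bound comes from a variant of the block matrices in [LL, §8].

**Proposition 2.2.** Let a nontrivial $F$-cocharacter $\lambda$ give the grading $\mathfrak g=\bigoplus_{|d|\le e}\mathfrak g_d$, and put $\sigma=\sum_{d>0}d\dim\mathfrak g_d$. Then $2\delta(\mathfrak g)\ge\sigma/(eN)$.

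*Proof.* Let $X_0$ be the generic point of $\mathfrak g$. Put $\tau=\operatorname{Ad}\lambda(t)$ and $X=t^{-2e}\tau X_0$. Use a homogeneous basis, of degrees $d_i$; note that $\sum d_i=0$. The minor of $\operatorname{ad}X$ with rows $I$ and columns $I'$ has pole order at most
$$2eN-\sum_{i\notin I}(e-d_i)-\sum_{i\notin I'}(e+d_i)\le2eN.$$
So $c(X)\le 2eN$.

The derivatives of $X$, together with $[X,\mathfrak g_R]$, span $t^{-2e}\tau(\mathfrak g_R+[X_0,\tau^{-1}\mathfrak g_R])$. Since $X_0$ is regular semisimple, $\operatorname{ad}X_0$ is injective on $\mathfrak g_{>0}$. Hence $c(X)+m(X)\ge2eN+\sigma$. ∎

Taking two blocks of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ proves the lower bounds in Theorem A.

## 3. A constraint on extremal families

Let $\mathfrak d=\mathfrak g\otimes k[\eta]/(\eta^2)$, with the form "coefficient of $\eta$ in $\langle x,y\rangle$". For $X\in\mathfrak g_K$ put
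$$\mathfrak z=\{Y\in\mathfrak g_R:[X,Y]\in\mathfrak g_R\},\qquad \mathfrak D=\{Y+\eta[X,Y]\bmod t: Y\in\mathfrak z\}\subset\mathfrak d .$$
Then $\mathfrak D\cong\mathfrak z/t\mathfrak z$ is an isotropic Lie subalgebra of dimension $N$, so it is Lagrangian.

Let $\mathfrak h$ be the image of $\mathfrak D$ in $\mathfrak g_k$. If $c(X)>0$, then $\mathfrak h$ centralizes the leading coefficient of $X$. If $\mathfrak g$ is the traceless part of a central simple algebra, then $R\oplus\mathfrak z$ and $k\oplus\mathfrak h$ are associative algebras.

A cocharacter $\lambda$ of an $F$-split torus, with rational coefficients allowed, grades $\mathfrak d$ by
$$\deg\mathfrak g_d=d,\qquad\deg\eta=2.$$
By a *filtration* we mean a $G(k[\eta]/\eta^2)$-conjugate of the resulting decreasing filtration. It induces filtrations on $\mathfrak D$ and on $\mathfrak D^{ab}=\mathfrak D/[\mathfrak D,\mathfrak D]$. Put
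$$\deg\mathfrak D=\sum_j j\dim\operatorname{gr}_j\mathfrak D,\qquad \operatorname{gen}\mathfrak D=\sum_j(2-j)_+\dim\operatorname{gr}_j\mathfrak D^{ab}.$$

**Theorem 3.1.** If $X$ is extremal, then for every filtration
$$\delta(\mathfrak g)\cdot\deg\mathfrak D\le\operatorname{gen}\mathfrak D.$$

*Proof.* Replacing $X$ by $\operatorname{Ad}(g)X+\nu$ conjugates $\mathfrak D$ by $(1+\eta\nu)g$. So we may assume that the filtration is given by $\lambda$ itself.

The lattice $\mathfrak z$ is dual to $\mathfrak g_R+[X,\mathfrak g_R]$. Hence $c(X)$ is the length of $\mathfrak g_R/\mathfrak z$, and $m(X)$ is the length of $\mathfrak z/\mathfrak z_0$, where
$$\mathfrak z_0=\{Y\in\mathfrak z:\langle\partial X,Y\rangle\in R\text{ for all }\partial\}.$$
For $Y,Y'\in\mathfrak z$, the three quantities $\langle X,[Y,Y']\rangle$, $\langle X,[\partial Y,Y']\rangle$ and $\langle X,[Y,\partial Y']\rangle$ lie in $R$. Differentiating the first gives
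$$[\mathfrak z,\mathfrak z]\subset\mathfrak z_0.\tag{1}$$

For a small rational $\varepsilon>0$ put
$$X'=t^{2\varepsilon}\operatorname{Ad}\lambda(t^\varepsilon)X.$$
This is defined over a ramified extension of $K$; we normalize lengths so that $t$ has valuation $1$. Suppose $Y\in\mathfrak z$ has image of filtration degree $j$ in $\mathfrak D$. For small $\varepsilon$, the element $Y'=t^{-j\varepsilon}\operatorname{Ad}\lambda(t^\varepsilon)Y$ is integral, and so is $[X',Y']$. Applying this to a basis of $\mathfrak z$ that lifts an adapted basis of $\mathfrak D$ gives
$$c(X')\le c(X)-\varepsilon\deg\mathfrak D.$$

By (1), $\mathfrak z/(\mathfrak z_0+t\mathfrak z)$ is a quotient of $\mathfrak D^{ab}$. Lift an adapted basis of it to $Y_1,\dots,Y_a\in\mathfrak z$, preserving the degrees $j_1,\dots,j_a$. The matrix $(\langle\partial X,Y_i\rangle)_{\partial,i}$, read modulo $R$, has image isomorphic to $\mathfrak z/\mathfrak z_0$. This module needs $a$ generators, so some $a\times a$ minor has pole order $m(X)$. Since $\langle\partial X',Y_i'\rangle=t^{(2-j_i)\varepsilon}\langle\partial X,Y_i\rangle$,
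$$m(X')\ge m(X)-\varepsilon\sum(2-j_i)\ge m(X)-\varepsilon\operatorname{gen}\mathfrak D.$$
Now use $m(X')\le\delta(\mathfrak g) c(X')$ and $m(X)=\delta(\mathfrak g) c(X)$. ∎

The case $\lambda=0$ reads
$$\delta(\mathfrak g)\le \dim\mathfrak h^{ab}/\operatorname{codim}\mathfrak h.\tag{2}$$

## 4. Choosing a filtration

**Proposition 4.1.** There are constants $0<\delta_*<1/6$ and $n_0$ with the following property. Let $n\ge n_0$, and let $\mathfrak D\subset\mathfrak{sl}_n(\mathbb C[\eta]/\eta^2)$ be a Lagrangian subalgebra whose image $\mathfrak h$ consists of nilpotent matrices. Then some filtration satisfies $\deg\mathfrak D>0$ and $\operatorname{gen}\mathfrak D\le\delta_*\deg\mathfrak D$.

The obstacle is the part of $\mathfrak D$ of degree below $1$. We make that part as small as possible, and then show that what remains produces enough commutators to cancel its contribution to $\operatorname{gen}\mathfrak D$.

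### Step 1. A minimization problem

Let $J\subset\mathfrak{gl}_n(\mathbb C[[\eta]])$ be the preimage of $\mathfrak D\oplus\mathbb C\eta I$. It is a Lie subalgebra of $\mathfrak{gl}_n(\mathbb C((\eta)))$, and it is its own orthogonal for the form "coefficient of $\eta$ in $\operatorname{tr}xy$".

A basis of $\mathbb C[[\eta]]^n$ and a vector $\lambda\in\mathbb R^n$ define a filtration with $\deg(\eta^iE_{ab})=\lambda_a-\lambda_b+2i$. Setting $\eta=1$ identifies $J_j=\operatorname{gr}_jJ$ with a subspace of
$$\mathcal M_j=\operatorname{span}\{E_{ab}:\lambda_a-\lambda_b\equiv j \bmod 2\}.$$
Self-duality gives
$$\dim J_j+\dim J_{2-j}=\dim \mathcal M_j.\tag{3}$$
Put
$$\Psi_1=\sum_{j<1}(1-j)\dim J_j,\qquad\Psi_2=\sum_{j<1}(1-j)^2\dim J_j .$$

Choose the basis and $\lambda$ to minimize $\Psi_2$. A minimum exists with $\lambda$ rational, for the following reasons. As a function of $\lambda$, $\Psi_2$ depends only on which Plücker coordinates of $\mathfrak D\oplus\mathbb C\eta I$ vanish, so only finitely many functions occur. Each is continuous and is a rational convex quadratic on each cell of a locally finite rational hyperplane arrangement. Each tends to infinity on $\mathbb R^n/\mathbb R(1,\dots,1)$, because $\eta^2\mathfrak{gl}_n\subset J$.

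For comparison, make $\mathfrak h$ strictly upper triangular and take $\lambda_a=-2a/n$. For $a<b$, at most one of $E_{ab}$ and $\eta E_{ba}$ has degree below $1$, and no other monomial contributes. So the minimum satisfies
$$\Psi_2\le\sum_{a<b}\Big(1-\frac{2(b-a)}n\Big)^2=\frac{(n-1)(n-2)}6\le\frac{n^2}6.\tag{4}$$

### Step 2. Balancing

Write $\mathbb C^n=\bigoplus V_\theta$ according to the class $\theta$ of $\lambda_a$ modulo $2$, and put $L=\prod \mathrm{GL}(V_\theta)$. We claim that $(J_j)_{j<1}$ is $L$-semistable in the product of Grassmannians polarized with weights $1-j$.

Otherwise the Hilbert–Mumford criterion gives filtrations $\mu$ of the $V_\theta$ with $\sum_{j<1}(1-j)\deg_\mu J_j>0$. Choose a basis of each $V_\theta$ adapted both to $\mu$ and to the flag of subspaces $\operatorname{span}\{e_a:\lambda_a\le x\}\cap V_\theta$. This change of basis comes from an element of $\mathrm{GL}_n(\mathbb C[\eta])$ that is homogeneous of degree zero, so it does not change the filtration. In the new basis, replacing $\lambda$ by $\lambda+\varepsilon\mu$ changes $\Psi_2$ by
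$$-2\varepsilon\sum_{j<1}(1-j)\deg_\mu J_j+O(\varepsilon^2).$$
This contradicts minimality.

By the Kempf–Ness theorem [KN], the orbit closure contains a point $(J'_j)_{j<1}$ at which the moment map vanishes. Use the inner product $(x,y)=\operatorname{tr}x^*y$. From now on $x$ and $y$ run over the disjoint union of orthonormal bases of the $J_j'$, and $\omega_y=1-j$ for $y$ in the basis of $J'_j$. The moment map equation is
$$\Delta:=\sum_y\omega_y\,y^*y=\sum_y\omega_y\,yy^*.\tag{5}$$
After a unitary change of basis in $L$, we have $\Delta=\operatorname{diag}(d_a)$, with $\sum d_a=\Psi_1$.

### Step 3. There are many commutators

For $u>0$ let $r_u$ be the dimension of the span of the $[x,y]$ with $\omega_x+\omega_y=u$. By semicontinuity,
$$r_u\le\dim\operatorname{gr}_{2-u}[J,J]\le\dim J_{2-u}.\tag{6}$$

**Lemma 4.2.** $\sum_u u\,r_u\ge2\Psi_1-O(n^{11/6})$, with an absolute implied constant.

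*Proof.* Define operators on $n\times n$ matrices by
$$\Phi(z)=\sum\omega_y\,y^*zy,\qquad W(z)=\sum\omega_y\,(y,z)\,y .$$
Both have squared Hilbert–Schmidt norm $\sum\omega_x\omega_y|(x,y)|^2$. The $y$ with $\omega_y$ in a given interval $(2i,2i+2]$ are orthonormal. By (4), only $O(n^{2/3})$ such intervals are occupied. The triangle and Cauchy–Schwarz inequalities give
$$\|\Phi\|_{HS}=\|W\|_{HS}=O(n^{4/3}).\tag{7}$$

Put $\beta=n^{5/6}$, $P=(\Delta+\beta)^{-1}$ and $H(z)=Pz+zP$. Consider the positive semidefinite Hermitian forms
$$S_u(w)=\frac1{2u}\sum_{\omega_x+\omega_y=u}\omega_x\omega_y\,\big|(H^{1/2}w,[x,y])\big|^2 .$$
As an operator, $S_u$ has rank $r_u$ and its range lies in $\mathcal M_{-u}$. We estimate $\sum u\operatorname{tr}S_u$ from both sides.

*Upper bound.* Write $H^{1/2}w=z_1+z_2$, where $z_1=(H^{-1/2}w)P$ and $z_2=P(H^{-1/2}w)$. Put $f(x,y)=(z_1y^*-y^*z_2,\,x)$. Then
$$(H^{1/2}w,[x,y])=f(x,y)-f(y,x).$$
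When $\omega_x+\omega_y=u$, Cauchy–Schwarz gives
$$\frac{\omega_x\omega_y}{u}|f(x,y)-f(y,x)|^2\le\omega_y|f(x,y)|^2+\omega_x|f(y,x)|^2 .$$
For fixed $y$ and $u$, the relevant $x$ are orthonormal. Bessel's inequality and (5) yield
$$S_u(w)\le\sum_y\omega_y\|z_1y^*-y^*z_2\|^2=\operatorname{tr}(z_1\Delta z_1^*)+\operatorname{tr}(z_2^*\Delta z_2)-2\operatorname{Re}(z_1,\Phi z_2).$$
Comparing matrix entries shows that the two traces add up to at most $\|w\|^2$. The last term is at most their sum, so $S_u\le2$.

The maps $w\mapsto z_i$ have norm at most $\beta^{-1/2}$. So by (7) we also have $S_u\le1+\Xi$, where $\Xi\ge0$ is independent of $u$ and
$$\operatorname{tr}\Xi\le n\|\Xi\|_{HS}=O(n^{3/2}).$$
Let $\Pi_u$ be the projection onto the range of $S_u$. Then
$$\operatorname{tr}S_u\le r_u+\min\{\operatorname{tr}(\Xi\Pi_u),\,r_u\}.$$
The $\Pi_u$ with $u\in(2i,2i+2]$ are mutually orthogonal, so
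$$\sum_{u\le n^{1/6}}u\operatorname{tr}(\Xi\Pi_u)=O(n^{1/3}\cdot n^{3/2}).$$
By (6), $\sum_{u>n^{1/6}}u\,r_u=O(n^{-1/6}\Psi_2)$. Therefore
$$\sum u\operatorname{tr}S_u\le\sum u\,r_u+O(n^{11/6}).$$

*Lower bound.* Expanding the commutators,
$$\sum u\operatorname{tr}S_u=\sum_{x,y}\omega_x\omega_y\,(xy,H(xy))-\operatorname{Re}\sum_{x,y}\omega_x\omega_y\,(yx,H(xy)).$$
The second sum equals $\sum\omega_x(x,\Phi(Px))+\sum\omega_y(y,\Phi^*(yP))$. Its absolute value is at most $2\|\Phi\|_{HS}\|W\|_{HS}/\beta=O(n^{11/6})$.

For the first sum, put $q_{ab}=\sum\omega_y|y_{ab}|^2$. By (5), the $a$-th row and the $a$-th column of $(q_{ab})$ both sum to $d_a$. The first sum equals
$$\sum_{a,b}q_{ab}\Big(\frac{d_b}{d_a+\beta}+\frac{d_a}{d_b+\beta}\Big)\ge\sum_{a,b}q_{ab}\Big(2-\frac\beta{d_a+\beta}-\frac\beta{d_b+\beta}\Big)\ge2\Psi_1-2\beta n .$$
Comparing the two bounds proves the lemma. ∎

### Step 4. Proof of Proposition 4.1

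Let $\alpha=\lambda_a-\lambda_b$, with $a$ and $b$ independent and uniform in $\{1,\dots,n\}$. Writing $\{\alpha\}$ for the fractional part, put
$$I_1=\tfrac12\mathbb E\operatorname{dist}(\alpha,2\mathbb Z),\quad I_2=\tfrac12\mathbb E\,\{\alpha\}(1-\{\alpha\}),\quad I_3=\tfrac12\mathbb E(|\alpha|-1)_+ .$$

Use (3) for $1\le j<2$, and $2-j\le2(1-j)$ for $j\le0$. This gives
$$\sum_{j<2}(2-j)\dim J_j\le\tfrac12\dim \mathcal M_1+\sum_{0<j<1}j\dim \mathcal M_j+2\Psi_1=I_1n^2+2\Psi_1 .$$
Now $\mathfrak D^{ab}$ is a filtered quotient of $J/[J,J]$. So (6) and Lemma 4.2 cancel the last term:
$$\operatorname{gen}\mathfrak D\le I_1n^2+O(n^{11/6}).\tag{8}$$

Since $\mathfrak D\oplus\mathbb C\eta I$ is Lagrangian, the sum of $|j-1|$ over its $n^2$ degrees is half the corresponding sum for $\mathfrak{gl}_n(\mathbb C[\eta]/\eta^2)$. That half is $n^2(1+2I_3)$. Hence
$$\deg\mathfrak D+2\ge2n^2(1+I_3)-2\Psi_1.$$
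Also, by (4),
$$\Psi_1\le\Psi_2+\sum_{0<j<1}j(1-j)\dim \mathcal M_j\le(\tfrac16+I_2)n^2 .$$
Therefore
$$\deg\mathfrak D\ge2n^2\big(\tfrac56-I_2+I_3\big)-2.\tag{9}$$

With $\phi_l=\frac1n\sum_ae^{\pi il\lambda_a}$, Fourier expansion gives
$$I_1=\frac14-\frac2{\pi^2}\sum_{l>0\text{ odd}}\frac{|\phi_l|^2}{l^2},\qquad I_2=\frac1{12}-\frac2{\pi^2}\sum_{l>0\text{ even}}\frac{|\phi_l|^2}{l^2}.$$
So $\deg\mathfrak D\ge\frac32n^2-2$, and
$$\frac{I_1}{2(\frac56-I_2+I_3)}\le\frac16.$$

The supremum of this ratio over all $n$ and $\lambda$ is strictly below $1/6$. Indeed, along a sequence approaching $1/6$, both $I_3$ and every $\phi_l$ with $l>0$ would tend to zero. The $\lambda_a$ would then equidistribute modulo $2$, so eventually every interval of length $3/2$ would contain at most $4/5$ of them. Two half-lines at distance $3/2$ would then each contain at least a tenth of them. This forces $I_3\ge1/200$, a contradiction.

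Take $\delta_*$ strictly between this supremum and $1/6$. The proposition follows from (8) and (9). ∎

## 5. The local upper bound

Put $\delta_n=\delta(\mathfrak{sl}_n(\mathbb C))$.

**Proposition 5.1.** There is a constant $C$ with $\delta_n\le\delta_*+Cn^{-1/4}$ for all $n\ge2$.

*Proof.* Choose $C\ge4$ so that the bound holds for $n<n_0$, and argue by induction. Let $n\ge n_0$ and let $X$ be extremal. Finite extensions of $k$ are admissible here, and they change neither $c$ nor $m$.

Suppose the algebra $\bar k\oplus\mathfrak h_{\bar k}$ has no nontrivial idempotent. Then it is local, so $\mathfrak h_{\bar k}$ consists of nilpotent matrices. Since $\bar k\cong\mathbb C$ as abstract fields, Proposition 4.1 and Theorem 3.1 give $\delta_n\le\delta_*$.

Otherwise, after extending $k$, a nontrivial idempotent lifts to $R\oplus\mathfrak z$, because $R$ is complete. Conjugate it to a diagonal idempotent. The off-diagonal blocks of $X$ are then integral, so we may assume $X=X_1\oplus X_2$, with blocks of sizes $n_1,n_2\ge1$.

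Let $c_i,m_i$ be the invariants of the traceless part of $X_i$, and put $b=\ell(Y\mapsto X_1Y-YX_2)$. Then $c(X)=c_1+c_2+2b$. We need two estimates.

First,
$$c_i\le 2b\,n_i/(n-n_i).\tag{10}$$
To see this for $i=1$, triangularize $X_2$ over the valuation ring of a finite extension of $K$, with eigenvalues $\xi_j$. Block-triangular minors give $b\ge\sum_j\ell(X_1-\xi_j)$. Subadditivity of $\ell$ gives $c_1\le2n_1\ell(X_1-\xi_j)$ for every $j$. The case $i=2$ is symmetric.

Second,
$$m(X)\le m_1+m_2+2b/(n_1n_2).\tag{11}$$
Project $M(X)$ to the two traceless diagonal blocks. The kernel consists of classes $fZ$, where $f\in K$ and $Z$ is a fixed nonzero constant traceless block-scalar matrix. By (1), $f\operatorname{tr}(YY')\in R$ whenever $Y,Y'$ lie in the two opposite off-diagonal blocks of $\mathfrak z$. Each of these lattices has rank $n_1n_2$ and colength $b$, so their Gram determinant has valuation $2b$. Some $\operatorname{tr}(YY')$ therefore has valuation at most $2b/(n_1n_2)$. This proves (11).

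For $0<x<1$, concavity gives $x^{3/4}-x\le(1-x)/4$. With $x=n_i/n$, (10) implies
$$(n_i^{-1/4}-n^{-1/4})\,c_i\le \tfrac12 bn^{-1/4}.$$
By (11) and induction,
$$m(X)\le(\delta_*+Cn^{-1/4})(c_1+c_2)+Cbn^{-1/4}+4b/n\le(\delta_*+Cn^{-1/4})\,c(X).\qquad∎$$

## 6. From $\mathbb Z_p$ to $\mathbb Z$

**Proposition 6.1.** For $n\ge3$, $\rho(\mathrm{SL}_n(\mathbb Z))\le2\delta_n+1/(n-1)$.

The inequality $\rho(\mathrm{SL}_n(\mathbb Z_p))\le\rho(\mathrm{SL}_n(\mathbb Z))$ holds by density. So Propositions 2.2, 5.1 and 6.1 prove Theorem A, with any $\rho_*$ strictly between $2\delta_*$ and $1/3$.

**Lemma 6.2.** Fix $n$, $l$ and $s\ge2\delta_n$. Then $\zeta_{\mathrm{SL}_n(\mathbb Z/p^l)}(s)$ is bounded as $p\to\infty$.

*Proof.* Throughout, $p$ is large and implied constants depend only on $n,l,s$. Hadas [H] proved that for large $p$ the groups $\mathrm{SL}_n(\mathbb Z/p^l)$ and $\mathrm{SL}_n(\mathbb F_p[t]/t^l)$ have the same character degrees, with multiplicities.

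Put $A=\mathrm{Mat}_n(\mathbb F_p[t]/t^l)$. The product of $\mathrm{SL}_n$ and the scalars has index at most $n$ in $A^\times$, and the two factors meet in at most $n$ elements. So it suffices to show $\zeta_{A^\times}(s)\ll p^l$.

For a finite $\mathbb F_p$-algebra $B$ and $f\in B^*$, let $\operatorname{rk}f$ be the rank of the alternating form $f([\,,])$. Put
$$Z(B)=\sum_{f\in B^*}p^{-(1+s/2)\operatorname{rk}f}.$$

*(a) $Z(A)\ll p^l$.* Identify $A^*$ with $t^{-l}\mathfrak{gl}_n[t]/\mathfrak{gl}_n[t]$. The scalars contribute a factor $p^l$. The traceless elements of rank $c$ form a scheme over $\mathbb Z$. The generic point $X$ of a complex component has $c(X)=c$, and that component has dimension at most $c(X)+m(X)\le(1+\delta_n)c$. So the scheme has $O(p^{(1+\delta_n)c})$ points over $\mathbb F_p$, and it contributes $O(1)$.

*(b) Let $L$ be a semisimple subalgebra of $A$. For any cocycle on $L^\times$, the sum of $(\dim\pi)^{-s}$ over the irreducible projective representations with that cocycle is $O(Z(L))$.*

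By Green's classification [G], the characters of $\mathrm{GL}_a(\mathbb F_q)$ attached to semisimple classes with $u$ distinct eigenvalues number $O(q^u)$ and have degree $\gg q^{a(u-1)/2}$. Hence
$$q\,\zeta_{\mathrm{SL}_a(\mathbb F_q)}(s)\ll\zeta_{\mathrm{GL}_a(\mathbb F_q)}(s)\ll q+q^{a-a(a-1)s/2}\ll Z(\mathrm{Mat}_a(\mathbb F_q)).$$
The last step counts only scalar and regular elements. The derived group $L'$ of $L^\times$ is a product of special linear groups, and its Schur multiplier is trivial for large $p$. Each of its irreducible representations lies under at most $[L^\times:L']$ of the projective representations in question. This proves (b).

*(c) $\zeta_{A^\times}(s)\ll Z(A)$.* Consider chains that start with $A_0=A$ and continue as follows. Put $N_i=\operatorname{rad}A_i$, and choose $\tau_i\in\operatorname{Irr}(1+N_i)$, lying over $\tau_{i-1}$ if $i>0$. By the orbit method, $\tau_i$ corresponds to the orbit of some $f_i\in N_i^*$. Its stabilizer in $A_i^\times$ is the unit group of the algebra
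$$A_{i+1}=N_i+\{a\in A_i:f_i([a,N_i])=0\}.$$
We have $N_i\subset N_{i+1}$, and the chain stabilizes at some triple $(B,\mathcal N,\tau)$. Put $E=[A:B]\dim\tau$ and $L=B/\mathcal N$.

By Clifford theory, the conjugacy classes of chains partition $\operatorname{Irr}(A^\times)$. A class accounts for the representations induced from $\operatorname{Irr}(B^\times\mid\tau)$. Since $|B^\times|\asymp|B|$, part (b) shows that the class contributes $O(E^{-s}Z(L))$ to $\zeta_{A^\times}(s)$.

Every $f\in A^*$ also determines a chain, by taking $f_i=f|_{N_i}$. A given chain is determined by every extension of every $\varphi\in\mathcal N^*$ in the orbit of $\tau$. There are $(\dim\tau)^2$ such $\varphi$, and the chain has $[A^\times:B^\times]$ conjugates.

Since the chain has stabilized, Wedderburn's theorem embeds $L$ as a complement to $\mathcal N$ with $\varphi([L,\mathcal N])=0$. Each $f'\in L^*$ is the restriction of exactly $[A:B]$ extensions $f$ of $\varphi$. For such an $f$, the sum of maximal isotropic subspaces of $\mathcal N$ and of $L$ is isotropic. Hence $p^{\operatorname{rk}f}\le E^2p^{\operatorname{rk}f'}$. The class therefore contributes $\gg E^2\cdot E^{-2-s}Z(L)$ to $Z(A)$. This proves (c) and the lemma. ∎

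*Proof of Proposition 6.1.* Write $\zeta_p=\zeta_{\mathrm{SL}_n(\mathbb Z_p)}$. Fix $s_0>2\delta_n$ and $s>s_0+1/(n-1)$.

By [AKOV2, Theorem 2.8], there is a fixed finite set of pairs $(a,b)$ such that, for almost all $p$, $\zeta_p(\sigma)-1\ll\sum p^{a-b\sigma}$ whenever $\sigma$ exceeds the local abscissa by a fixed amount. The implied constant is independent of $p$. In particular $\zeta_p(s_0)\ll p^{e}$ for some $e$.

A nontrivial irreducible representation of $\mathrm{SL}_n(\mathbb Z_p)$ has degree at least $p^{n-1}-1$. If it does not factor modulo $p^l$, its degree is at least $p^l$. Both facts follow by restricting to the column subgroup $\mathbb Z_p^{n-1}$ and counting the $\mathrm{SL}_{n-1}(\mathbb Z_p)$-orbit of a character, since $p^l\mathbb Z_p^{n-1}$ normally generates the congruence subgroup of level $p^l$. Hence
$$\zeta_p(s)-1\le(p^{n-1}-1)^{s_0-s}\,\zeta_{\mathrm{SL}_n(\mathbb Z/p^l)}(s_0)+p^{l(s_0-s)}\zeta_p(s_0).$$
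Choose $l$ with $l(s-s_0)\ge e+2$. By Lemma 6.2, the right side is summable over $p$.

Finally, $\zeta_{\mathrm{SL}_n(\mathbb Z)}=\zeta_{\mathrm{SL}_n(\mathbb C)}\prod_p\zeta_p$, and the first factor has abscissa $2/n\le2\delta_n$ [LL]. ∎

## 7. Proof of Theorem B

In type $A_1$ we have $\dim\mathfrak h\le1$, so (2) gives $\rho(U)\le1=r/\kappa$, and equality follows. In the other types, by (2), it suffices to prove the following over an algebraically closed field.

**Proposition 7.1.** Let $\mathfrak g$ be simple of rank at least $2$, and let $\mathfrak h$ be a subalgebra centralizing a nonzero element. Then $2\dim\mathfrak h^{ab}<\operatorname{codim}\mathfrak h$.

Let $h=2\kappa/r$ be the Coxeter number.

**Lemma 7.2.** If a set $E$ of positive roots contains no solution of $\alpha+\beta=\gamma$, then $2|E|\le\kappa+r$.

*Proof.* We may assume the root system is irreducible.

In the simply laced case, normalize $(\alpha,\alpha)=2$. For $\alpha\in E$, the other positive roots not orthogonal to $\alpha$ form $h-2$ pairs, one for each $A_2$ containing $\alpha$. The set $E$ contains at most one root from each pair. The Gram matrix of $E$ has trace $2|E|$ and rank at most $r$, so
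$$4|E|^2/r\le\sum_{\alpha,\beta\in E}(\alpha,\beta)^2\le(h+2)|E|.$$
This is the claim.

For $B_r$ and $C_r$, join two weights of the standard representation when their difference lies in $\pm E$. The graph has no triangle. By Mantel's theorem it has at most $r(r+1)$ edges in type $B$, and at most $r^2$ in type $C$. Each root gives two edges, except that each of the $r$ long positive roots of $C_r$ gives one. So $2|E|\le r^2+r$ in both cases.

For $G_2$, the long roots and the short roots each form an $A_2$, so $|E|\le4$.

For $F_4$, let $E$ contain $a$ long and $b$ short roots. The three $B_4$ subsystems give $3a+b\le30$, and the three $C_4$ subsystems give $a+3b\le30$. As $a$ and $b$ are integers, $a+b\le14$. ∎

Let $\mathfrak u$ be a subalgebra of nilpotent elements in a semisimple Lie algebra $\mathfrak s$. Then
$$2\dim\mathfrak u^{ab}\le\dim\mathfrak s-\dim\mathfrak u,\tag{12}$$
and the inequality is strict if $\mathfrak s$ is simple of rank at least $2$.

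Indeed, degenerating $\mathfrak u$ under a generic cocharacter to a sum of positive root spaces can only enlarge $\mathfrak u^{ab}$. The roots that survive in $\mathfrak u^{ab}$ then satisfy the hypothesis of Lemma 7.2, and $\dim\mathfrak u\le\kappa$. Equality forces $\dim\mathfrak u=\kappa$, so that $\dim\mathfrak u^{ab}=r$ and $\kappa=r$.

*Proof of Proposition 7.1.* In type $A_2$, centralizers of nonzero elements have dimension $2$ or $4$. Those of dimension $4$ have one-dimensional abelianization, and there is no abelian subalgebra of dimension $3$. The claim follows in this case, so assume $h\ge4$.

Passing to the algebraic hull preserves $[\mathfrak h,\mathfrak h]$. So assume $\mathfrak h=\mathfrak r\ltimes\mathfrak u$ is algebraic, with Levi factor $\mathfrak r$. Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak r$, and let $\mathfrak c\subset\mathfrak t$ be the centre of $\mathfrak r$, of dimension $z$. Let $\mathfrak l\subset\mathfrak l'$ be the centralizers of $\mathfrak t$ and $\mathfrak c$ in $\mathfrak g$, and put $\mathfrak u_0=\mathfrak u\cap\mathfrak l$.

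The images of $\mathfrak c$ and $\mathfrak u_0$ span $\mathfrak h^{ab}$, so $\dim\mathfrak h^{ab}\le z+\dim\mathfrak u_0^{ab}$. By (12), applied to $[\mathfrak l,\mathfrak l]$,
$$\dim\mathfrak l/(\mathfrak h\cap\mathfrak l)\ge2\dim\mathfrak u_0^{ab}.$$
The space $\mathfrak h\cap\mathfrak l'^\perp$ lies in $\mathfrak u$, so it is isotropic. The simple factors of a proper Levi subalgebra have Coxeter number less than $h$. Hence
$$\dim\mathfrak l^\perp/(\mathfrak h\cap\mathfrak l^\perp)\ge\tfrac12\dim\mathfrak l'^\perp\ge zh/2\ge2z.$$
Adding these gives the weak inequality. It is strict in each of the following cases.

* If $\mathfrak t=0$, this is the strict form of (12).
* If $\mathfrak t\ne0$ and $z=0$, then $\mathfrak l^\perp$ generates $\mathfrak g$, so it is not contained in $\mathfrak h$.
* If $z>0$, equality forces $z=r$ and $\dim\mathfrak u=\kappa$. Then $\mathfrak h$ is a Borel subalgebra, which centralizes no nonzero element. ∎

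## 8. Proof of Theorem C

Put $n=2d$. The lower bound $1/d=r/\kappa$ is [LL, Proposition 6.6]. The lower bound $d^2/(4d^2-1)$ is Proposition 2.2.

For the upper bound, let $X$ be extremal over $k$. The algebra $D_k$ is a division algebra, by Lang–Nishimura applied to the projective hypersurface defined by the reduced norm. Write the subalgebra $k\oplus\mathfrak h\subset \mathrm{Mat}_2(D_k)$ as $\mathcal S\oplus\mathcal N$, with $\mathcal S$ semisimple and $\mathcal N$ the radical.

Let $a=\dim\mathcal S$, and let $z$ be the dimension of its centre. Over $\bar k$, $\mathcal S$ is a product of $z$ matrix algebras whose sizes sum to at most $n$. Therefore
$$n^2-a\ge n(z-1).\tag{13}$$
If $\mathcal N=0$, then (2) and (13) give $\rho(U)\le2(z-1)/(n^2-a)\le1/d$.

Suppose $\mathcal N\ne0$. Then $\mathcal N D_k^2$ is a $D_k$-line with an $\mathcal S$-stable complement. After conjugation, $\mathcal S$ is diagonal and $\mathcal N$ lies in the upper right block $\mathfrak u\cong D_k$.

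Use the filtration with $\lambda=(1,0)$. Then $\operatorname{gr}_{-1}\mathfrak D=0$ and $\operatorname{gr}_0\mathfrak D=\mathcal S\cap\mathfrak g_k$. By self-duality, the pieces of degrees $0,1,2,3$ have dimensions $a-1$, $d^2$, $2d^2-a$ and $d^2$. So $\deg\mathfrak D=2(n^2-a)$.

Let $b$ be the dimension of the centralizer of $\mathcal S$ in $\mathfrak u$. The algebra $\operatorname{gr}_0\mathfrak D$ acts semisimply on $\mathfrak u\oplus\eta\mathfrak u^-$, and its invariants form a nondegenerate space of dimension $2b$. Since $\operatorname{gr}_1\mathfrak D$ is isotropic, its coinvariants have dimension at most $b$. Theorem 3.1 gives
$$\rho(U)\le\frac{2(z-1)+b}{4d^2-a}.$$

If $\mathcal S$ is not a division algebra, it contains $\operatorname{diag}(1,0)$. Then $b=0$, and (13) bounds the ratio by $1/d$.

If $\mathcal S$ is a division algebra, the double centralizer theorem gives $b\le d^2/a$, and we have $a\le d^2$ and $z\le d$. There are three cases.

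* If $a=1$, the ratio is $d^2/(4d^2-1)$.
* If $a\ge2$ and $d=2$, it is at most $4/12<1/d$.
* If $a\ge2$ and $d\ge3$, it is at most $1/4$, because
$$8(z-1)+4d^2/a+a\le8(d-1)+2d^2+2\le4d^2.$$

This proves Theorem C. ∎
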